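# The fourth term in the ground state energy of heavy atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state energy of a heavy atom or molecule is known through the Dirac–Schwinger term, with remainder $O(Z^{5/3-\delta})$. We find the next term for nearly neutral systems. It has order $Z^{3/2}$, it oscillates almost periodically in $Z^{1/3}$, and the new remainder is $O(Z^{31/21+\varepsilon})$. This confirms the prediction of Córdoba, Fefferman and Seco, and shows that $O(Z^{3/2})$ is the sharp remainder in the three-term formula.

## 1. Results

Let $E_N$ be the bottom of the spectrum of
$$\mathbf H_N=\sum_{j\le N}\big(-\Delta_j-V(x_j)\big)+\sum_{j<k}|x_j-x_k|^{-1},\qquad V(x)=\sum_{m\le M}\frac{Z_m}{|x-y_m|},$$
on $\bigwedge^NL^2(\mathbb R^3;\mathbb C^q)$. Put $Z=\sum Z_m$ and $a=\min_{m\ne m'}|y_m-y_{m'}|$, with $a=\infty$ for an atom. Throughout, $Z$ is large and $Z_m\ge c_0Z$. Constants depend only on $q,M,c_0$ and an arbitrarily small $\varepsilon>0$.

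Write $\mathcal P(w)=\frac q{15\pi^2}w^{5/2}$ and $\mathcal C(f)=\frac12\iint f(x)f(y)|x-y|^{-1}$. The neutral Thomas–Fermi potential, density and energy satisfy
$$W=V-\rho*|x|^{-1},\quad \rho=\mathcal P'(W),\quad \int\rho=Z,\quad E^{\rm TF}=-\int\mathcal P(W)-\mathcal C(\rho).$$
Adding the Scott, Dirac and Schwinger corrections gives
$$E^{(3)}=E^{\rm TF}+\frac q8\sum_mZ_m^2-\Big(1+\frac q9\Big)\frac q{8\pi^3}\int W^2 .$$

**Previous results.** The first term was proved by Lieb and Simon [LS]. The second is due to Hughes [Hu] and Siedentop–Weikard [SW], and to Ivrii–Sigal [IS] for molecules. Fefferman and Seco [FS2] proved $E_Z=E^{(3)}+O(Z^{5/3-\delta})$ for atoms, with a small $\delta>0$. Ivrii's main theorem [Iv, §4.3] uses the correlation estimates of Bach [Ba] and Graf–Solovej [GS]. It gives
$$E_Z=E^{(3)}+O\big(Z^{5/3}(Z^{-\delta}+(aZ^{1/3})^{-\delta})\big),\qquad a\ge Z^{-1/3},\tag{1.1}$$
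and the analogue for ions. To my knowledge these are still the best remainders; see [Si] for a recent account. The recent preprint [OA] supersedes the bounds on excess negative charge in [Iv], but it does not refine (1.1).

Englert and Schwinger [ES] derived energy oscillations heuristically. Córdoba, Fefferman and Seco [CFS] proposed an explicit sum as the next term and proved that this sum has size $Z^{3/2}$. Whether it occurs in the energy remained open.

**New results.** Let $\varphi(r)$ be the Thomas–Fermi potential of the neutral atom with $Z=1$, and let $\Lambda^2=\max r^2\varphi$. For $0<\lambda<\Lambda$ put
$$F(\lambda)=\frac1\pi\int\Big(\varphi-\frac{\lambda^2}{r^2}\Big)_+^{1/2}dr,\qquad T(\lambda)=\frac1{2\pi}\int\Big(\varphi-\frac{\lambda^2}{r^2}\Big)_+^{-1/2}dr .$$
With $\mathsf b(x)=\operatorname{dist}(x,\mathbb Z)^2-\frac1{12}$, define
$$\Theta(h)=\sum_{\lambda\in h(\mathbb N_0+\frac12),\ \lambda<\Lambda}\frac\lambda{T(\lambda)}\,\mathsf b\Big(\frac{F(\lambda)}h\Big).$$
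This is the sum of [CFS], rescaled and written with $(l+\frac12)^2$ in place of $l(l+1)$.

**Theorem 1.** *If $N\ge Z-Z^{5/8}$ and $a\ge Z^{-2/7}$, then*
$$E_N=E^{(3)}+q\sum_mZ_m^{4/3}\,\Theta(Z_m^{-1/3})+O\big(Z^\varepsilon(Z^{31/21}+a^{-35/6})\big).$$
*For atoms, and whenever $a\ge Z^{-1/4}$, the remainder is $O(Z^{\frac32-\frac1{42}+\varepsilon})$.*

**Corollary 2.** *Let the $Z_m$ be integers and $N=Z$. Let $\Phi$ be the almost periodic function (5.4), which is nonzero and has mean zero.*

*(a) If $a\ge Z^{-1/4}$, then $E_Z=E^{(3)}+q\sum_mZ_m^{3/2}\Phi(Z_m^{1/3})+o(Z^{3/2})$. For atoms,*
$$-\infty<\liminf Z^{-3/2}(E_Z-E^{(3)})<0<\limsup Z^{-3/2}(E_Z-E^{(3)})<\infty .$$

*(b) Add the nuclear repulsion and minimize over the $y_m$. The infimum equals the sum of the energies of the neutral atoms up to $O(Z^{31/21+\varepsilon})$. Every minimizing configuration has $a\gtrsim Z^{-31/147-\varepsilon}$.*

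One ingredient is a new many-body bound. We write $H^-=\min(H,0)$.

**Theorem 3.** *For all $N$ and all positions of the nuclei,*
$$E_N\ge \operatorname{Tr}(-\Delta-W)^--\mathcal C(\rho)-\frac q{8\pi^3}\int W^2-CZ^{4/3+\varepsilon}.$$

We do not improve the results of [Iv] for $a\le Z^{-2/7}$, for strongly positive ions, or for charges of different orders of magnitude.

## 2. Preliminaries

Kernels are scalar. Traces and densities include the spin factor $q$, except in §§4–5. Put
$$\ell(x)=\min_m|x-y_m|,\qquad \zeta^2=\min(Z/\ell,\ \ell^{-4}),\qquad \hbar=(\zeta\ell)^{-1},\qquad \kappa=\tfrac{2q}{3\pi}.$$

### 2.1. Quoted results

**(TF)** [LS, L1]. We have $\Delta\varphi=\kappa\varphi^{3/2}$, with $r\varphi\to1$ at $0$ and $\kappa r^2\varphi^{1/2}\to12$ at $\infty$. The atomic potentials $W_m=Z_m^{4/3}\varphi(Z_m^{1/3}|x-y_m|)$ satisfy $\max W_m\le W\le\sum W_m$. By elliptic regularity,
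$$W\asymp\zeta^2,\qquad|\partial^\beta W|\lesssim\zeta^2\ell^{-|\beta|}.\tag{2.1}$$

**(FS)** [FS1]. $F''\le-c<0$ on $(0,\Lambda)$. This theorem is computer-assisted, and it is also an input to [FS2].

**(So)** [So]. Let $H$ be self-adjoint and semibounded, and equal to $-h^2\Delta-Y$ on a fixed ball where $Y$ is smooth. Let $\psi$ be smooth and supported in a smaller concentric ball. Then for small $h$,
$$\operatorname{Tr}\psi H^-=-h^{-3}\int\psi\,\mathcal P(Y_+)+O(h^{-1}),$$
with a constant depending only on bounds for $\psi$, $Y$ and their derivatives on the ball.

**(L)** [L2, L3]. If $0\le\gamma\le1$ and $\operatorname{Tr}\gamma\le N$, then $E_N$ is at most the Hartree–Fock energy of $\gamma$. Also, $E_N$ is constant for $N\ge2Z+M$. We may therefore assume $N\le3Z$.

**(vdC)** [KN]. If $f''\le-\tau<0$ on $[x_1,x_2]$, then
$$\Big|\sum_{x_1\le l\le x_2}e^{2\pi if(l)}\Big|\lesssim(|f'(x_2)-f'(x_1)|+1)(\tau^{-1/2}+1).$$

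For $Y\ge0$ and $P=1(-\Delta-Y<0)$, the Lieb–Thirring and Cwikel–Lieb–Rozenblum inequalities give
$$\int\rho_P^{5/3}\lesssim\int Y^{5/2},\qquad \operatorname{Tr}P\lesssim\int Y^{3/2}.\tag{2.2}$$

### 2.2. A local Weyl law

Let $\Pi_w(u)=(2\pi)^{-3}\int_{|p|^2<w}e^{ipu}dp$. For $w\asymp\zeta^2$,
$$|\Pi_w(u)|\lesssim\frac{\zeta^3}{(1+\zeta|u|)^2},\qquad|\partial_w\Pi_w(u)|\lesssim\frac\zeta{1+\zeta|u|},\qquad\frac q2\int\frac{\Pi_w(u)^2}{|u|}du=\frac{qw^2}{8\pi^3}.\tag{2.3}$$
Estimates of the following kind are classical. We give a short proof by Pleijel's method [Pl].

**Lemma 4.** *Let $Z^{-1}\le\ell(z)\le1$. Let $Y\in L^2+L^\infty$ be real and satisfy (2.1) on $B(z,\ell(z)/2)$. Then $P=1(-\Delta-Y<0)$ satisfies*
$$|P(x,y)-\Pi_{Y(y)}(x-y)|\lesssim\zeta^3\hbar^{1-\varepsilon},\qquad x,y\in B(z,c\ell(z)).$$

*Proof.* Rescale so that $\zeta=1$ and $|\partial^\beta Y|\lesssim\hbar^{|\beta|}$. For $\eta\ge\eta_0=\hbar^{1-\varepsilon}$ put
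$$k=\sqrt{Y(y)+i\eta},\qquad\sigma=\operatorname{Im}k\asymp\eta/|k|,\qquad u=x-y,\qquad r=|u|.$$
Let $S=rp(u)$, where $p=k+p_1+\dots+p_J$, each $p_j$ is a homogeneous polynomial of degree $j$, and $J\varepsilon\ge1$. Then
$$(\nabla S)^2=p^2+2p\,u\cdot\nabla p+r^2(\nabla p)^2,\qquad-\Delta\frac{e^{iS}}{r}=\big((\nabla S)^2-ir\Delta p\big)\frac{e^{iS}}r\quad(r>0).$$
Match $(\nabla S)^2$ with the Taylor series of $Y+i\eta$. This determines $2(j+1)kp_j$ recursively. Each $kp_j$ is a polynomial in $k^{-2}$ with real coefficients of size $O((\hbar r)^j)$. Hence $\operatorname{Im}p\ge\sigma/2$ when $\hbar r$ is small.

Let $G_y=\chi(\hbar u)e^{iS}/4\pi r$, where the cutoff $\chi$ equals $1$ near $0$ and has small support. Then $(-\Delta-Y-i\eta)G_y=\delta_y+f_y$, where
$$|f_y|\lesssim\big((\hbar r)^{J+1}+\hbar^2r/|k|\big)e^{-\sigma r/4}/r .$$
So $\|G_y\|_2\lesssim\sigma^{-1/2}$ and $\|f_y\|_2\lesssim\hbar^2|k|^{-1}\sigma^{-3/2}$.

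The resolvent $R_\eta=(-\Delta-Y-i\eta)^{-1}$ has a symmetric kernel. Therefore
$$R_\eta(x,y)=G_y(x)-\int G_xf_y+\int(R_\eta f_x)f_y .$$
Since $\|R_\eta\|\le1/\eta$, we obtain
$$\Big|R_\eta(x,y)-\frac{e^{ikr}}{4\pi r}\Big|\lesssim\frac{\hbar^2}{\sigma^2|k|}+\frac{\hbar r}{|k|}e^{-\sigma r/2}.$$
The right side is $O(1)$, and its integral over $\eta\ge\eta_0$ is $O(\hbar)$. In particular $\operatorname{Im}R_{\eta_0}(x,x)\lesssim1$.

Now use the identity
$$1(t<0)=\frac12-\frac1\pi\int_{\eta_0}^\infty\frac{t\,d\eta}{t^2+\eta^2}-\frac1\pi\frac{\eta_0t}{t^2+\eta_0^2}+g(t),\qquad|g(t)|\lesssim\frac{\eta_0^2}{t^2+\eta_0^2}.$$
Apply it to $-\Delta-Y$ and to the free operator $-\Delta-Y(y)$, and subtract the kernels at $x\ne y$. The $g$-terms are $O(\eta_0)$ by Cauchy–Schwarz and the diagonal bound. This proves the claim for $x\ne y$, and continuity gives it for $x=y$. ∎

## 3. Proof of Theorem 3

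As in [Ba, GS], we decompose the interaction into balls. There are two changes. The following lemma retains the small variance $t-e$, and we apply it with a raised Fermi level.

**Lemma 5.** *Let $X,P$ be one-particle projections with $t=\operatorname{Tr}XPX<\infty$, and put $e=\operatorname{Tr}(PXP)^2$. Let $\Psi$ be a normalized fermionic state with density matrix $\gamma$. Put $\mathsf N=d\Gamma(X)$ and $\nu=\operatorname{Tr}\gamma P^\perp XP^\perp$. Then for every real $\mathsf m$,*
$$\big\langle(\mathsf N-\mathsf m)^2-\mathsf N\big\rangle\ge-e-(2+4t)\nu-\big(4\sqrt e+2\sqrt{t(t-e)}\big)\sqrt\nu .$$

*Proof.* Write $\mathsf N-\mathsf m=B+B^*+G$ with $B=d\Gamma(PXP^\perp)$. Then
$$(\mathsf N-\mathsf m)^2=|G+2B|^2-2B^*B+B^2+B^{*2}+[B,B^*]+[B,G]+[G,B^*].$$
Since $X^2=X$, the three commutators minus $\mathsf N$ add up to
$$-d\Gamma\big(PXPXP+P^\perp XPXP^\perp+P^\perp XP^\perp+2PXPXP^\perp+2P^\perp XPXP\big).$$
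The first three terms contribute at least $-e-2\nu$.

For an orthonormal basis $(u_j)$ we have $d\Gamma(KL)=\sum a^*(Ku_j)a(L^*u_j)$. Hence
$$\|d\Gamma(KL)\Psi\|^2\le\|K\|_{\rm HS}^2\operatorname{Tr}\gamma L^*L .$$
Taking $L=XP^\perp$ gives $\|B\Psi\|^2\le t\nu$ and $|\operatorname{Tr}\gamma PXPXP^\perp|\le\sqrt{e\nu}$. Finally,
$$\|B^*\Psi\|^2=\|B\Psi\|^2+\langle[B,B^*]\rangle\le t\nu+t-e .$$
Dropping $|G+2B|^2$ proves the lemma. ∎

Put $H=-\Delta-W$, $\mu=Z^{1+\varepsilon}$, $P=1(H<\mu)$ and $\mathcal N=\operatorname{Tr}\gamma P^\perp$. For a ball $B(z,r)$, let $X$ be its indicator, let $\mathsf m=\int X\rho$, and let $\Xi=\langle(\mathsf N-\mathsf m)^2-\mathsf N\rangle$.

With $d\sigma=dz\,dr/(2\pi r^5)$, the formula of [FL] reads $|x-y|^{-1}=2\int X(x)X(y)\,d\sigma$. Since $H\ge H^-+\mu P^\perp$, it gives
$$\langle\mathbf H_N\rangle\ge\operatorname{Tr}H^-+\mu\mathcal N-\mathcal C(\rho)+\int\Xi\,d\sigma.\tag{3.1}$$
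The spectrum of $\mathsf N$ consists of nonnegative integers. Hence
$$\Xi\ge-\mathsf m-\tfrac14,\qquad\Xi\ge-2\mathsf m\min(1,\langle\mathsf N\rangle).\tag{3.2}$$

*Large balls.* By (3.2), the balls with $r\ge c\ell(z)$ contribute at least $-C\int\rho/\ell\ge-CZ^{4/3}$. From now on $r<c\ell(z)$.

*Centres outside $\mathcal G=\{\mu^{1/2}\le\zeta\le Z\}$.* On a shell $\ell\asymp s$ we have $\int\min(1,\langle\mathsf N\rangle)dz\lesssim\min(s^3,Nr^3)$. By (3.2), the shell costs at most $C\zeta^3s^2N^{1/3}$. The dyadic sum of these costs is $O(\mu Z^{1/3})$.

*Centres in $\mathcal G$.* Put $n=\zeta r$ and $\tau=\zeta/Z+\mu/\zeta^2$. Then
$$\hbar\le\tau\le2,\qquad\int_{\mathcal G}\zeta^4\tau\lesssim Z^{4/3+\varepsilon}.$$
Let $t_0,e_0$ be $t,e$ computed with $\Pi_{W(z)}$ in place of $P$. By (2.1) and (2.3),
$$\int_0^\infty\frac{e_0\,dr}{2\pi r^5}=\frac{qW(z)^2}{8\pi^3},\qquad0\le t_0-e_0\lesssim n^2\log(2+n),\qquad|\mathsf m-t_0|\lesssim n^5\hbar^2 .$$
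It remains to bound $\int(\Xi+e_0)d\sigma$ from below over these balls.

Where $n^2\tau>1$, use the first bound in (3.2). The loss is at most $C\int_{\mathcal G}\zeta^4(\tau\log Z+\hbar)$.

Now let $n^2\tau\le1$. Lemma 4 with $Y=W+\mu$ gives $t\lesssim n^3$. Together with (2.3), it also gives, on the ball,
$$|P(x,y)-\Pi_{W(z)}(x-y)|\lesssim Z^\varepsilon\tau\zeta^3\frac{1+n}{1+\zeta|x-y|}.$$
Hence $|e-e_0|\lesssim Z^{2\varepsilon}\tau n^4$ and $t-e\lesssim Z^{2\varepsilon}n^2$. Also $e\le\min(t,t^2)\lesssim n^5$. For $r\ge1/Z$, Lemma 5 now yields
$$\Xi+e_0\gtrsim-Z^{2\varepsilon}\tau n^4-Z^\varepsilon n^{5/2}\sqrt\nu-(1+n^3)\nu .$$
For $r<1/Z$, (3.2) and $\langle\mathsf N\rangle\le2t+2\nu$ yield $\Xi\gtrsim-n^6-n^3\nu$.

The terms without $\nu$ integrate to $O(Z^{4/3+4\varepsilon})$. For the others, note that $\nu$ is the integral over the ball of the density of $P^\perp\gamma P^\perp$. In particular $\int\nu\,dz=\frac{4\pi}3r^3\mathcal N$.

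- The term $\nu$ occurs only for $r\ge1/Z$, so it costs $CZ\mathcal N$.
- The term $n^3\nu$ occurs only for $r^2\zeta^3\le Z$, so it also costs $CZ\mathcal N$, by Fubini.
- By Cauchy–Schwarz in $z$ and $\int\zeta^5\lesssim Z^{7/3}$, the square-root term costs $CZ^{7/6+2\varepsilon}\mathcal N^{1/2}$.

The term $\mu\mathcal N$ in (3.1) absorbs all three, up to $O(Z^{4/3+3\varepsilon})$. Since $\varepsilon$ is arbitrary, Theorem 3 follows. ∎

## 4. A uniform second-order Bohr–Sommerfeld rule

We study $H_h=-h^2\Delta-\varphi$ for small $h$. We follow each eigenvalue as Planck's constant tends to $0$, where the eigenvalue becomes hydrogenic. The combination of hypervirial and Hellmann–Feynman identities used for this goes back to formal perturbation theory [SD].

### 4.1. Classical estimates

Put $t=\log r$, $D=\partial_t$, $U=r^2\varphi$, $v=-\partial_r(r\varphi)$ and $v_0=v(0)$. From (TF) and $\partial_rv=-\kappa r\varphi^{3/2}$ we get $0<v\le v_0$ and $r^{-1}-v_0\le\varphi\le r^{-1}$. We also get
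$$U\asymp\min(r,r^{-2}),\quad|D^jU|\lesssim U,\quad|D^jv|\lesssim(1+r)^{-4},\quad|D^j(v-v_0)|\lesssim r^{1/2}.$$

The function $p=DU/U=1-v/\varphi$ tends to $1$ as $r\to0$ and to $-2$ as $r\to\infty$. We claim that $Dp<0$. With $Y=\kappa r^2\varphi^{1/2}$,
$$Dp=Y-(1-p)(2-p),\quad DY=(1+\tfrac p2)Y,\quad D^2p=(1+\tfrac p2)Y+(3-2p)Dp .$$
If $p>-2$ and $Dp\ge0$ at some point, then $p$ increases from there on. If $p=-2$ and $Dp<0$, then $p$ decreases from there on. Both contradict $p\to-2$. The remaining case $p=-2$, $Dp=0$ is an equilibrium of the system and cannot be reached. This proves the claim.

For $E\le0$ and $\lambda>0$ put
$$Q=U+Er^2-\lambda^2,\qquad\omega^2=U+|E|r^2+\lambda^2,\qquad[x]=\min(1,|x|),$$
and assume $\max Q>0$. The function $DQ=r^2(p\varphi+2E)$ has a single zero $t_*$, and $2|E|=p_*\varphi_*$ there. In
$$DQ/U=(p-p_*)+p_*(1-\varphi_*/\varphi)$$
both terms have the sign of $t_*-t$. Since $D\log\varphi\le-1$, the second has modulus $\gtrsim p_*(1+\varphi_*/\varphi)[t-t_*]$. If $p_*\le\frac12$, the first has modulus $\gtrsim[t-t_*]$ by compactness. Thus
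$$|DQ|\asymp(U+|E|r^2)[t-t_*].$$
So $Q$ has exactly two zeros $t_\pm=\log r_\pm$. Integrating from $t_\pm$ gives first $[t_\pm-t_*]^2\asymp(Q/\omega^2)(t_*)$, and then
$$|Q|\asymp\omega^2[t-t_-][t-t_+].\tag{4.1}$$

Put $d=[t_+-t_-]$ and $\int_*=\int_{t_--1}^{t_++1}dt$. Define
$$A(G)=\int GQ_+^{-1/2}dt,\qquad A_k(G)=\partial_{\lambda^2}^kA(G),\qquad\bar g=\frac{A(r^2g)}{A(r^2)},$$
where $G$ is held fixed when differentiating. A *weight* is a function $w>0$ with $w(t)\asymp w(t')$ for $|t-t'|\le1$. By (4.1), $A(w)\asymp\int_*w/\omega$. Moreover,
$$|\partial_E^iA_k(G)|\lesssim\int_*w\,r^{2i}\omega^{-1-2i-2k}\qquad\text{if }|D^jG|\le w\text{ for }j\le2(i+k).\tag{4.2}$$
When $i+k=2$, three derivatives of $G$ suffice, at the price of a factor $1/d$.

To prove this, use a partition of unity into short intervals, and divide $Q$ on each by a frozen value of $\omega^2$. By (4.1) there are three cases.

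- If $Q$ stays away from zero, differentiate under the integral.
- If $DQ$ stays away from zero, take $Q$ as the integration variable.
- Otherwise $Q=\delta^2-x^2$ in a Morse coordinate $x$, with $\delta\asymp d$. The integral becomes $\int_{-\pi/2}^{\pi/2}\tilde G(\delta\sin\theta)d\theta$. This is even in $\delta$, so each derivative in $\delta^2$ costs two derivatives of $\tilde G$. The last one may instead cost one derivative and a factor $1/\delta$.

The radial action is $I=\frac1\pi\int Q_+^{1/2}dt$. It satisfies $I_E=A(r^2)/2\pi$, $I_\lambda=-\lambda A(1)/\pi$ and $I\lesssim d^2$. At $E=0$ we have $I=F$ and $I_E=T$. We use the coordinates
$$\xi=(I,\lambda)\in\Omega=\{0<\lambda<\Lambda,\ 0<I\le F(\lambda)\},$$
and write $E=\mathcal E(\xi)$. Put
$$\alpha=I+\lambda,\qquad\delta=F(\lambda)-I,\qquad L=(\lambda+\delta)^{-1},\qquad\omega_+=\omega(t_+)\ge\lambda .$$
Comparison with the Coulomb action gives
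$$0\le\mathcal E+(2\alpha)^{-2}\le v_0.\tag{4.3}$$

Since $U/r$ decreases, $\omega^2\gtrsim\omega_+^2\min(1,r/r_+)$. Since $2|E|\le\varphi(r_-)$, we have $r_-\asymp\lambda^2$. Hence $I_E\asymp r_+^2/\omega_+$ and $-I_\lambda\asymp1$.

In the *inner regime* $|E|\ge1$, the inequalities $p\varphi/2\le|E|\le\varphi$ at $r_+$ give $r_+\asymp1/|E|$. In the *outer regime* $|E|<1$, the equation $Q(t_+)=0$ gives $1/r_+\asymp\lambda+|E|^{1/4}$. Using (4.3) and $\delta=\int_E^0I_E$, we conclude that
$$\alpha\asymp(1+|E|)^{-1/2},\quad L\asymp1+\frac1{\lambda+|E|^{1/4}},\quad r_+\asymp\alpha^2L,\quad\omega_+\asymp\frac\alpha L,\quad I_E\asymp(\alpha L)^3.\tag{4.4}$$

Write $u\in S(\varpi)$ if $|\partial_E^i\partial_\lambda^ku|\lesssim\varpi\,(r_+/\omega_+)^{2i}\lambda^{-k}$ for all $i,k$. If all $D^jG$ are $O(w)$, then (4.2) gives $A_k(G)\in S(\int_*w\omega^{-1-2k})$. In particular $I_E\in S(r_+^2/\omega_+)$ and $I_\lambda\in S(1)$. So $\partial_I$ maps $S(\varpi)$ to $S(\varpi/\omega_+)$, and $\nabla_\xi$ maps it to $S(\varpi/\lambda)$.

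For a function $g$ put $|g|_3=\max_{j\le3}\sup|D^jg|$. Then (4.2) gives
$$|\partial_I\bar g|\lesssim|g|_3/\omega_+,\qquad|\partial_I^2\bar g|\lesssim|g|_3/(\omega_+^2d).\tag{4.5}$$

Define
$$G_1=r^2(v-\bar v),\qquad b=-\frac1{12\pi}\big(A_1(D^2G_1)-A_2(G_1D^2Q)\big).$$
In the inner regime take $v_*=v-v_0$ and $w_1=r^2(r+r_+)^{1/2}$. In the outer regime take $v_*=v$ and $w_1=r^2((1+r)^{-4}+L^{-3})$. In both cases
$$\int_*w_1\omega^{-1}\lesssim\alpha^4,\qquad\int_*w_1\omega^{-3}\lesssim\alpha^2L^2.$$
Hence $\bar v_*\in S(\alpha L^{-3})$ and $|D^jG_1|\lesssim w_1$. Expand $G_1=r^2v_*-\bar v_*r^2$ and $D^2Q=D^2U+4Er^2$, and note that $E\in S(\omega_+^2/r_+^2)$. At fixed $E$ we have $\partial_\lambda\bar v=2\lambda A_1(G_1)/A(r^2)$. It follows that
$$b\in S(\alpha^2L^2),\qquad\nabla_\xi\bar v\in S(1).\tag{4.6}$$

Finally, $DQ=r^2(\varphi-v+2E)$, $A(DQ)=0$ and $A(Q)=\pi I$. Therefore
$$I-\lambda I_\lambda=2I_E(\bar v-E),\qquad\text{that is,}\qquad\xi\cdot\nabla\mathcal E=2(\bar v-\mathcal E).\tag{4.7}$$
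Integrating along rays and using (4.3), we get
$$\mathcal E(\xi)=-\frac1{4\alpha^2}+2\int_0^1s\,\bar v(s\xi)\,ds.\tag{4.8}$$

### 4.2. Quantum and classical averages

Let $\mathcal Lf=2QDf+fDQ$. Consider weights with $(r/r_-)^2\lesssim w/w(t_-)\lesssim r/r_-$ for $r\le r_-$. For such a weight put
$$\tilde w=w/r\quad(t<t_-),\qquad\tilde w=\frac1\omega\int_{t_--1}^t\frac w\omega\quad(t\ge t_-).$$

**Lemma 6.** *Let $G$ be smooth, with $A(G)=0$ and $|D^jG|\le w$ for $j\le K$, where $K\ge2$. Then $\mathcal Lf=G$ has a smooth solution that is bounded as $r\to0$ and satisfies*
$$|D^jf|\lesssim\tilde w\quad(1\le j<K),\qquad|D^Kf|\lesssim\tilde w/d.$$

*Proof.* For $t<t_+$ set
$$f=\tfrac12\operatorname{sgn}(Q)|Q|^{-1/2}\int_{t_-}^tG|Q|^{-1/2}.$$
For $t>t_-$ use the same formula with base point $t_+$. The two definitions agree because $A(G)=0$. Writing $Q=(t-t_-)Q_1$, we have
$$f(t)=\tfrac12Q_1(t)^{-1/2}\int_0^1(GQ_1^{-1/2})\big(t_-+s(t-t_-)\big)s^{-1/2}ds\qquad(t<t_+).\tag{4.9}$$
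There is a symmetric formula at $t_+$, so $f$ is smooth.

We first work within distance $1$ of $t_\pm$, and normalize $w\asymp\omega\asymp1$ there. We claim that $D^jf=O(1)$ for $0\le j<K$ and that $D^Kf=O(1/d)$. If $d$ is bounded below, this follows from (4.9) and its mirror image.

Let $d$ be small, and put $x=t-\frac12(t_-+t_+)$. Consider the map sending a constant $c$ and a polynomial $f_0$ of degree at most $K-2$ to the $(K-1)$-jet of $c+\mathcal Lf_0$ at $x=0$. For $d=0$,
$$\mathcal Lx^j=(j+1)D^2Q(0)x^{j+1}+O(x^{j+2}).$$
So the map is uniformly invertible for small $d$. Subtracting a suitable $\mathcal Lf_0$, we may assume $G=c+O(|x|^K)$. Then $A(G)=0$ forces $c=O(d^K)$.

With $X=d+|x|$ we now have $|D^jG|\lesssim X^{K-j}$, and $|D^jQ_1^{-1/2}|\lesssim X^{-1/2-j}$ for $x\le0$. At the intermediate point in (4.9), the value of $X$ lies between $csX$ and $CX$. Hence $|D^jf|\lesssim X^{K-1-j}$ for $j\le K$. The case $x\ge0$ is symmetric, and the claim follows.

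Elsewhere $|Q|\asymp\omega^2$. Integrate $D(|Q|^{1/2}f)=\pm\frac12G|Q|^{-1/2}$ from the zones just treated, and obtain the derivatives from $Df=(G-fDQ)/2Q$. This gives the bounds for $t\ge t_-$. For $t\le t_--1$ it gives $|f|\lesssim w(t_-)/r_-$. There $|D^jQ|\lesssim r$ for $j\ge1$, so $|D^jf|\lesssim rw(t_-)/r_-^2\lesssim w/r$ for $j\ge1$. ∎

Let $E<0$ be an eigenvalue of $H_h$ with angular momentum $l$, and put $\lambda=h(l+\frac12)$. In Langer's variables the radial equation is $h^2D^2\psi+Q\psi=0$, with $\int r^2\psi^2dt=1$. Write $\langle g\rangle=\int gr^2\psi^2dt$.

The function $\psi$ is $O(r^{1/2})$ at $0$ and decays exponentially at $\infty$. Integration by parts gives $\int Q\psi^2>0$ and, for the functions $f$ used below,
$$\int\big(\mathcal Lf+\tfrac{h^2}2D^3f\big)\psi^2dt=0.\tag{4.10}$$
Taking $f=1$, we obtain
$$\langle\varphi\rangle=\langle v\rangle-2E,\qquad\langle r^{-1}\rangle\le\langle\varphi\rangle+v_0\lesssim\alpha^{-2},\qquad\lambda^2\langle r^{-2}\rangle\le\langle\varphi\rangle.\tag{4.11}$$

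**Lemma 7.** *With the classical quantities evaluated at $(E,\lambda)$,*
$$|\langle g\rangle-\bar g|\lesssim h^2\alpha^{-2}L^3d^{-1}|g|_3,\qquad2I_E(\langle v\rangle-\bar v)=h^2b+O(h^4\lambda^{-2}\alpha^2L^2).$$

*Proof.* Apply Lemma 6 to $r^2(g-\bar g)$ with $K=3$ and $w=r^2$. Then $\tilde w\lesssim\omega_+^{-2}(rr_++r^2)$. The first bound follows from (4.10), (4.11) and (4.4).

For the second, solve $\mathcal Lf_1=G_1$ with $K=8$. In the inner regime, $\omega^2\asymp r+r^2/r_+$ for $r\ge r_-$. In the outer regime, $\omega^2\asymp U$ on $[r_-,r_+]$ and $\omega\gtrsim1/L$ beyond $r_+$. In both cases direct integration gives
$$\tilde w_1\lesssim w_2:=\alpha(r+r^2/r_+),\qquad\tilde w_2\lesssim\alpha(1+Lr^2).$$
Put $c_2=A(D^3f_1)/A(r^2)=O(\alpha/r_+)$, and solve $\mathcal Lf_2=D^3f_1-c_2r^2$ with $K=4$. Two applications of (4.10) yield
$$\langle v\rangle-\bar v=-\tfrac12h^2c_2+O\big(h^4\alpha(\lambda^{-2}\langle\varphi\rangle+L)\big).$$
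Recall that $h\lesssim\lambda\le1/L$. In the outer regime the last formula gives $\langle v\rangle\lesssim L^{-3}+h^2$. By (4.11), $\langle\varphi\rangle\lesssim1/(\alpha^2L)$ in both regimes. Inserting this and multiplying by $2I_E$ gives the stated error.

It remains to check that $-I_Ec_2=b$. The $A_k$ are finite-part integrals. They satisfy
$$A_{k+1}(GQ)=(k+\tfrac12)A_k(G),\qquad A_{k+1}(G\,DQ)=A_k(DG).$$
For $G=\mathcal Lf$ these rules give $A_1(D^2G)-A_2(GD^2Q)=6A(D^3f)$, as required. ∎

### 4.3. The eigenvalues

Let $E_{nl}$, $n\ge0$, be the min–max values of $H_h$ in angular momentum $l$. Associate with $E_{nl}$ the lattice point $\xi=(I,\lambda)=h(n+\frac12,l+\frac12)$. If $E_{nl}<0$, let $\hat\xi=(I(E_{nl},\lambda),\lambda)$. Call $\xi\in\Omega$ *good* if $\delta(\xi)\ge C_0h^2L(\xi)^2$, where $C_0$ is a large constant.

Since $F'\asymp-1$, we have $\delta(s\xi)\ge\delta(\xi)$ and $L(s\xi)\lesssim L(\xi)$ for $0<s\le1$. Put
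$$J(\xi)=\int_0^1b(s\xi)\,ds,\qquad\mathcal E_2=J/I_E .$$
By (4.6), $|\mathcal E_2|+\lambda|\nabla\mathcal E_2|\lesssim1/\alpha$.

**Proposition 8.** *(a) If $E_{nl}<0$, then $|\hat\xi-\xi|\lesssim h^2(\alpha L)(\hat\xi)^2$.*

*(b) If $\xi$ is good, then $E_{nl}<0$, the quantities $\alpha$ and $L$ are comparable at $\xi$ and $\hat\xi$, and*
$$E_{nl}=\mathcal E(\xi)+h^2\mathcal E_2(\xi)+O(h^4\lambda^{-3}).$$

*Proof.* Keep $n,l$ fixed and replace $h$ by $sh$, $0<s\le1$. This gives an increasing function $E(s)$ and points $\hat\xi_s=(\hat I_s,s\lambda)$. Comparison with hydrogen shows that $0\le E(s)+(2s\alpha(\xi))^{-2}\le v_0$. By (4.3), $\hat I_s/s\to I$ as $s\to0$.

The Hellmann–Feynman formula and (4.11) give $sE'=2(E+\langle\varphi\rangle)=2(\langle v\rangle-E)$. By (4.7) and Lemma 7,
$$\frac d{ds}\frac{\hat I_s}s=\frac{2I_E(\langle v\rangle-\bar v)}{s^2}=h^2b(\hat\xi_s)+O\big(h^4\lambda^{-2}(\alpha L)(\hat\xi_s)^2\big).\tag{4.12}$$

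(a) Calogero's bound [Ca], $n+1\le\frac2{\pi h}\int\varphi^{1/2}dr$, shows that $\alpha(\xi)\lesssim1$. Hence $E(s)\le-1$ for $s\le c$. Together with (4.4) and the monotonicity of $E(s)$, this gives $(\alpha L)(\hat\xi_s)\lesssim(\alpha L)(\hat\xi)$ for all $s\le1$. Now integrate (4.12).

(b) For small $s$ we have $E(s)<0$ and $\delta(\hat\xi_s)>\frac12\delta(s\xi)$. As long as this holds, $L(\hat\xi_s)\lesssim L(\xi)$. Part (a) then gives
$$|\hat I_s-sI|\le Ch^2L(\xi)^2\le\tfrac14\delta(s\xi).$$
By continuity these inequalities persist up to $s=1$.

Goodness implies $h^2L^2\le h^{2/3}$. So (a) also gives $\alpha(\hat\xi_s)\asymp s\alpha$ and $|\hat I_s-sI|\lesssim h^2\alpha^2L^2$. Since $|\partial_Ib|\lesssim\alpha L^3$, integrating (4.12) yields
$$\hat I_1-I=h^2J+O(h^4\alpha^3L^5+h^4\lambda^{-2}\alpha^2L^2).$$
Now apply Taylor's formula to $\mathcal E(\hat\xi)$, using $\partial_I\mathcal E=1/I_E$ and $|\partial_I^2\mathcal E|\lesssim\alpha^{-4}L^{-2}$. The error is $O(h^4L^2+h^4\lambda^{-2}/\alpha L)=O(h^4\lambda^{-3})$. ∎

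Call a lattice point of $\Omega$ *exceptional* if it is not good. Call a negative eigenvalue *exceptional* if its lattice point is not good. By (a), for each $l$ there are $O(1+h\lambda^{-2})$ of either kind. Also by (a), they satisfy $\delta\lesssim h^2L^2$, at $\xi$ or at $\hat\xi$ respectively. Hence $\alpha\asymp1$ and $|\mathcal E|\lesssim\delta L^{-3}\lesssim h^2$ at those points.

We will need the identity
$$24\pi J=A_1(D^2Q).\tag{4.13}$$
Call the right side $J^*$. As a functional of $Q$, it is translation invariant and homogeneous of degree $-\frac12$. Its variation in the direction $G_1$ is $-12\pi b$. By (4.7), $\xi\cdot\nabla_\xi Q=2Q-2DQ-2G_1$. Hence
$$\partial_s\big(sJ^*(s\xi)\big)=24\pi b(s\xi).$$
By scaling, $sJ^*(s\xi)$ tends as $s\to0$ to the value of $J^*$ for $\varphi=1/r$. That value is $0$, because then $A(1)=\pi/\lambda$, and in general
$$D^2Q=r^4\Delta\varphi+3DQ-2Q-2\lambda^2.\tag{4.14}$$
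This proves (4.13).

## 5. Summation

We use the Euler–Maclaurin formula. If $\nu$ points of $h(\mathbb N_0+\frac12)$ lie in $[0,X]$, then the sum of $u$ over them is
$$\frac1h\int_0^Xu+\Big(\nu-\frac Xh\Big)u(X)+\frac h{24}u'(0)+\frac h2\mathsf b\Big(\frac Xh\Big)u'(X)+O\Big(h^2\sup|u''|+h^2\!\int_0^X\![x/h]\,|u'''|\Big).\tag{5.1}$$
If only the first two terms are kept, the error is $O(h\sup|u'|+h\int|u''|)$.

### 5.1. The eigenvalue sum

**Proposition 9.**
$$\operatorname{Tr}H_h^-=-\frac1{15\pi^2h^3}\int\varphi^{5/2}dx+\frac1{8h^2}-\frac q{72\pi^3h}\int\varphi^2dx+\Theta(h)+O(|\log h|).$$

*Proof.* The multiplicity of $E_{nl}$ is $2\lambda/h$. Proposition 8 and the bounds on exceptional points give
$$\operatorname{Tr}H_h^-=\frac2h\sum_{\xi\in\Omega}\lambda(\mathcal E+h^2\mathcal E_2)+O(1).$$
The function $\lambda\mathcal E_2$ is bounded and has gradient $O(1/\alpha)$. So its sum can be replaced by the integral, at a cost $O(1)$.

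Write $\mathcal E=-\chi(\alpha)/4\alpha^2+\tilde{\mathcal E}$, where $\chi$ is smooth, equals $1$ near $0$, and has small support. The first part contributes
$$-\frac1{4h^2}\sum_{k\ge1}\chi(hk)=-\frac1{4h^3}\int_0^\infty\chi+\frac1{8h^2}+O(1).$$

By (4.6) and (4.8), $|\partial^\beta\tilde{\mathcal E}|\lesssim\lambda^{1-|\beta|}$ for $|\beta|\ge1$. On the curve $I=F(\lambda)$ we have $\tilde{\mathcal E}=0$ and $\partial_I\tilde{\mathcal E}=1/T$. Apply (5.1) in $I$. The $\mathsf b$-terms add up to $\Theta(h)$, and the errors add up to $O(\sum_lh/\lambda)=O(|\log h|)$.

Next apply (5.1) in $\lambda$ to $u=\lambda\int_0^F\tilde{\mathcal E}\,dI$. Here $u(\Lambda)=u'(\Lambda)=0$, $u''=O(1)$ and $u'''=O(1/\lambda)$. The remaining function $\lambda\partial_I\tilde{\mathcal E}(0,\lambda)$ is Lipschitz. Altogether,
$$\operatorname{Tr}H_h^-=\frac2{h^3}\iint_\Omega\lambda\mathcal E+\frac1{8h^2}+\frac{c_1}h+\Theta(h)+O(|\log h|),$$
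where
$$c_1=2\iint_\Omega\lambda\mathcal E_2+\frac1{12}\int\lambda\,\partial_I\tilde{\mathcal E}(0,\lambda)\,d\lambda+\frac1{12}\int\tilde{\mathcal E}(I,0)\,dI .$$
The leading coefficient is $-\iint I\,d(\lambda^2)\,dE=-\frac1{15\pi^2}\int\varphi^{5/2}dx$.

To compute $c_1$, restrict all three integrals to $\mathcal E\ge-K$. By (4.13), the first one equals $\frac1{24\pi}\int_{-K}^0A(D^2Q)\big|_{\lambda=0}^{I=0}\,dE$.

- At $I=0$ we have $A(G)=\pi G(t_*)(2/|D^2Q(t_*)|)^{1/2}$ and $r_*^2dE=2\lambda\,d\lambda$. This end contributes $-\frac1{12}\int\lambda\,\partial_I\mathcal E(0,\lambda)\,d\lambda$.
- At $\lambda=0$, (4.14) gives the contribution $\frac1{12}\int I\,dE-\frac1{24\pi}\int A(r^4\Delta\varphi)\,dE$.

As $K\to\infty$, the last term tends to
$$-\frac1{48\pi^2}\int\varphi^{1/2}\Delta\varphi\,dx=-\frac q{72\pi^3}\int\varphi^2dx.$$
Let $(I_K,0)$ and $(0,\lambda_K)$ be the ends of the curve $\mathcal E=-K$. After integration by parts, all the other terms add up to $\frac1{12}\big(KI_K+\frac1{4I_K}-\frac1{2\lambda_K}\big)$. By (4.3), this tends to $0$. ∎

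### 5.2. The density

Let $\varrho=1(H_h<0)(x,x)-\varphi^{3/2}/(6\pi^2h^3)$.

**Lemma 10.** *If $g$ is smooth, radial and supported where $r\asymp R$, then*
$$\Big|\int g\varrho\,dx\Big|\lesssim h^{-1}|\log h|\,|g|_3+h^{-5/3}R^{1/2}\|Dg\|_{L^1(dt)}.$$

*Proof.* Let $n_l$ be the number of negative $E_{nl}$, and put $g_F(\lambda)=\bar g(F(\lambda),\lambda)$. We first show that
$$\sum_{n<n_l}\langle g\rangle_{nl}=\frac1h\int_0^F\bar g\,dI+\Big(n_l-\frac Fh\Big)g_F+O(h\lambda^{-2}|g|_3).\tag{5.2}$$

If $d(\hat\xi)<1$, then $L\asymp1$ and $\hat\xi-\xi=O(h^2)$. So in all cases $1/d(\hat\xi)\lesssim I^{-1/2}$, where $I=h(n+\frac12)$. For good $\xi$, Lemma 7, Proposition 8 and (4.5) therefore give
$$\langle g\rangle_{nl}=\bar g(\xi)+O(h^2\alpha^{-2}L^3I^{-1/2}|g|_3).$$
The integral of $\alpha^{-2}L^3I^{-1/2}$ in $I$ is $O(\lambda^{-2})$, and so is its Riemann sum.

For exceptional eigenvalues and lattice points, replace $\langle g\rangle_{nl}$ and $\bar g(\xi)$ by $g_F$. If $\lambda^2\le h$, there are $O(h\lambda^{-2})$ of them. If $\lambda^2>h$, there are $O(1)$ of them, and each replacement costs $O((h/\lambda+h^2\lambda^{-3}+h^{3/2})|g|_3)$. Now (5.2) follows from (4.5) and the two-term form of (5.1).

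Multiply (5.2) by $2\lambda/h$ and sum over $l$. The errors give $O(h^{-1}|\log h||g|_3)$. The function
$$\lambda\int_0^F\bar g\,dI=\frac\lambda\pi\int g\,(U-\lambda^2)_+^{1/2}dt$$
vanishes at $\Lambda$, and by (4.2) its first two derivatives are $O(|g|_3)$. By (5.1), it contributes $(6\pi^2h^3)^{-1}\int g\varphi^{3/2}dx+O(|g|_3/h)$.

It remains to estimate $\frac2h\sum_l\lambda g_F\,(n_l-F/h)$. By Proposition 8,
$$\lfloor f_-\rfloor\le n_l\le\lfloor f_+\rfloor,\qquad f_\pm=F/h+\tfrac12\pm Ch\lambda^{-2}.$$
The terms with $\lambda\le C_1h^{1/2}$ are absorbed in the error of (5.2). For larger $\lambda$, with $C_1$ large, (FS) gives $\partial_l^2f_\pm\le-ch$, while $\partial_lf_\pm=O(1)$. By (vdC), on any interval of such $l$,
$$\Big|\sum e^{2\pi ikf_\pm}\Big|\lesssim(k/h)^{1/2},\qquad1\le k\le1/h.\tag{5.3}$$
The Erdős–Turán inequality with cutoff $k\le h^{-1/3}$ now shows that all partial sums of $n_l-F/h$ are $O(h^{-2/3})$.

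By Abel summation, it suffices to bound the supremum and the variation of $\lambda g_F=\frac\lambda{2\pi T}A(r^2g)$. In the coordinate $x$ defined by $U=\Lambda^2-x^2$,
$$A(r^2g)=\int_{-\pi/2}^{\pi/2}\Big(r^2g\frac{dt}{dx}\Big)\big(\sqrt{\Lambda^2-\lambda^2}\sin\theta\big)\,d\theta,\qquad\frac{dt}{dx}=-\frac{2x}{pU}.$$
This function of $\lambda$ has supremum and variation $O(R^2U(R)^{-1}\|Dg\|_1)$. It vanishes unless $\lambda^2\lesssim U(R)$. Since $\lambda/T\in S(\lambda^4)$, the bound for $\lambda g_F$ is $CR^2U(R)\|Dg\|_1\lesssim R^{1/2}\|Dg\|_1$. ∎

**Proposition 11.** *Let $\theta$ be radial and supported in $r\le h^{-1/2}$, with $|\theta|+|D\theta|\lesssim1$. Then $\mathcal C(\theta\varrho)\lesssim h^{-24/7-\varepsilon}$.*

*Proof.* Lemma 4 gives $|\varrho|\lesssim h^{-2-\varepsilon}\varphi/r$ for $h^2\le r\le1/h$, and (2.2) gives $\|\varrho\|_{5/3}\lesssim h^{-3}$. Hence $\|1_{r\lesssim h}\varrho\|_{6/5}\lesssim h^{-8/5}$. Since $\mathcal C(f)\lesssim\|f\|_{6/5}^2$, the region $r\lesssim h$ is negligible.

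Split the rest of $\theta$ into $O(|\log h|)$ pieces supported where $r\asymp R$. By duality with $\dot H^1$ and Hardy's inequality, it suffices to prove
$$\Big|\int g\varrho\Big|\lesssim h^{-12/7-\varepsilon}R^{1/2}$$
for radial $g$ supported where $r\asymp R$ with $\|g\|_{H^1(dt)}\le1$.

Let $g_s$ be the mollification of $g$ in $t$ at scale $s\le1$. Then $\|g-g_s\|_{L^1(dt)}\lesssim s$ and $|g_s|_3\lesssim s^{-5/2}$. With $R_1=\min(1,R)$, the pointwise bound and Lemma 10 give
$$\Big|\int g\varrho\Big|\lesssim h^{-2-\varepsilon}R_1s+h^{-1-\varepsilon}s^{-5/2}+h^{-5/3}R^{1/2}.$$
Take $s=h^{2/7}R_1^{-1/5}$. ∎

### 5.3. The oscillating term

The next lemma is essentially due to [CFS]. We include a proof.

Consider the pairs of positive integers $(k,j)$ for which $-F'(\lambda)=j/k$ has a solution $\lambda_{kj}\in(0,\Lambda]$. Put $S_{kj}=\max_\lambda(kF(\lambda)+j\lambda)$ and
$$\Phi(x)=\sum_{k,j}\frac{(-1)^{k+j}\,\lambda_{kj}\cos(2\pi S_{kj}x-\frac\pi4)}{\pi^2k^{5/2}\,T(\lambda_{kj})\,|F''(\lambda_{kj})|^{1/2}},\tag{5.4}$$
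where terms with $\lambda_{kj}=\Lambda$ are halved. There are $O(k)$ values of $j$ for each $k$, so the series converges absolutely.

**Lemma 12.** *We have $h^{1/2}\Theta(h)=\Phi(1/h)+o(1)$ as $h\to0$. Moreover, $\Phi\not\equiv0$.*

*Proof.* Insert $\mathsf b(x)=\sum_{k\ge1}(-1)^k(\pi k)^{-2}\cos2\pi kx$ into $\Theta$. The bound (5.3) also holds for the phase $F/h$, and it is trivial for $k>1/h$. So the $k$-th term of $h^{1/2}\Theta$ is $O(k^{-3/2})$, and its part with $\lambda\le\lambda_0$ is $O(\lambda_0^4k^{-3/2})$. For fixed $k$, away from $\lambda=0$, Poisson summation and stationary phase give the corresponding terms of (5.4). Dominated convergence proves the first claim.

By (FS), the admissible ratios $j/k$ are the rationals in a nondegenerate interval. Choose an admissible pair $(k_0,j_0)$ with $k_0$ minimal, and then with $j_0$ minimal. Every admissible $(k,j)$ has $j\ge j_0$. Otherwise $j/k\le j/k_0<j_0/k_0$, and $(k_0,j)$ would be admissible. Hence, with $\lambda^0=\lambda_{k_0j_0}$,
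$$S_{kj}\ge kF(\lambda^0)+j\lambda^0\ge S_{k_0j_0}>0 .$$
By strict concavity, equality throughout forces $(k,j)=(k_0,j_0)$. So the lowest frequency occurs exactly once and cannot cancel. ∎

## 6. Proof of Theorem 1 and Corollary 2

Put
$$a_1=\min(a,Z^{-1/4}),\qquad r_1=a_1^{7/6}\in[Z^{-1/3},Z^{-7/24}],\qquad\mathcal R=Z^{31/21}+r_1^{-5}.$$
Then $\mathcal R\asymp Z^{31/21}+a^{-35/6}$. Define $R$ by $R^{-7}=Z^{3\varepsilon}\mathcal R$, so that $r_1\ll R\ll1$. Let $H_0=-\Delta-W$ and $H_m=-\Delta-W_m$, and let $P_m=1(H_m<0)$ for $0\le m\le M$.

**Step 1: comparison of potentials.** On $B(y_m,a_1/2)$, the continuous function $u_m=W-W_m\ge0$ satisfies $\Delta u_m\ge\frac32\kappa W_m^{1/2}u_m$. It is $O(a_1^{-4})$ on the boundary. Since $\frac32\kappa r^2\varphi^{1/2}\to18>12$, the function $\ell^3+K/Z$ is a supersolution when $K$ is a large constant. The maximum principle gives
$$0\le u_m\lesssim r_1^{-6}(\ell^3+Z^{-1}).$$
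Consequently, on $B_m=B(y_m,2r_1)$,
$$u_m\lesssim\min(r_1^{-3},\zeta^2\hbar),\qquad\int_{B_m}\big(u_m\zeta^3\hbar+u_m^2\zeta\big)\lesssim r_1^{-5}.\tag{6.1}$$
In particular, $\int W^2=\sum_m\int W_m^2+O(r_1^{-5})$.

Put $\mathcal S_m=\operatorname{Tr}H_m^-+\int\mathcal P(W_m)$ and $\mathcal T=\sum_{m\ge1}\mathcal S_m-\int\mathcal P(W)$. By Proposition 9 with $h=Z_m^{-1/3}$,
$$\mathcal S_m=\frac q8Z_m^2-\frac{q^2}{72\pi^3}\int W_m^2+qZ_m^{4/3}\Theta(Z_m^{-1/3})+O(Z^{4/3}\log Z).$$
So it suffices to prove
$$E_N=\mathcal T-\mathcal C(\rho)-\frac q{8\pi^3}\int W^2+O(Z^{3\varepsilon}\mathcal R).\tag{6.2}$$

**Step 2: localization.** Choose a partition $\theta_0^2+\dots+\theta_M^2+\theta_\infty^2=1$ with $|\partial^\beta\theta|\lesssim\ell^{-|\beta|}$, as follows.

- For $1\le m\le M$, $\theta_m$ is radial about $y_m$, supported in $B_m$, and equal to $1$ on $B(y_m,r_1)$. The function $\theta_m^c=(1-\theta_m^2)^{1/2}$ obeys the same derivative bounds.
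- The function $\theta_\infty$ vanishes for $\ell\le R$ and equals $1$ for $\ell\ge2R$.

The localization formula is
$$\operatorname{Tr}H_m\theta P_m\theta=\operatorname{Tr}\theta^2H_m^-+\int|\nabla\theta|^2\rho_{P_m}.\tag{6.3}$$
In each use below, the last term is $O(r_1^{-5})$ by Lemma 4.

Apply (So) on balls of radius $c\ell$ with $r_1\le\ell\ll1$. Each ball gives an error $O(\zeta^3\ell)=O(\ell^{-5})$. The region $\ell\gtrsim1$ contributes $O(Z)$, by (6.3) and (2.2). Hence
$$\operatorname{Tr}\theta^2H_0^-=-\int\theta^2\mathcal P(W)+O(r_1^{-5}),\qquad\theta=\theta_0,\theta_\infty.\tag{6.4}$$
The same holds for $H_m$ and $W_m$ with $\theta=\theta_m^c$.

On $B_m$ we have $\mathcal P(W)=\mathcal P(W_m)+u_m\rho+O(\zeta u_m^2)$. Let $P=P_0$ or $P=P_m$. For $\ell\ge1/Z$, Lemma 4 and (6.1) give $|\rho_P-\rho|\lesssim\zeta^3\hbar^{1-\varepsilon}$. By (2.2), $\int_{\ell\le1/Z}\rho_P\lesssim Z^{1/5}$. Therefore
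$$\operatorname{Tr}\theta_m^2H_m^--\int\theta_m^2u_m\rho_P=\mathcal S_m-\int\theta_m^2\mathcal P(W)+O(Z^\varepsilon r_1^{-5}).\tag{6.5}$$

**Step 3: lower bound.** Use $\theta_mP_0\theta_m+\theta_m^cP_m\theta_m^c$ as a trial density matrix for $H_m$. By (6.3),
$$\operatorname{Tr}\theta_m^2H_0^-\ge\operatorname{Tr}\theta_m^2H_m^--\int\theta_m^2u_m\rho_{P_0}-Cr_1^{-5}.$$
With (6.4) and (6.5), this gives $\operatorname{Tr}H_0^-\ge\mathcal T-CZ^\varepsilon r_1^{-5}$. Theorem 3 now gives the lower bound in (6.2).

**Step 4: upper bound.** Let $\gamma=\sum_{m=0}^M\theta_mP_m\theta_m$, so that $0\le\gamma\le1$. Its Hartree–Fock energy is
$$\operatorname{Tr}H_0\gamma-\mathcal C(\rho)+\mathcal C(\rho_\gamma-\rho)-\frac q2\iint\frac{|\gamma(x,y)|^2}{|x-y|}.$$
By (6.3)–(6.5), $\operatorname{Tr}H_0\gamma=\mathcal T+O(R^{-7})$.

For the Coulomb term, write $\rho_\gamma-\rho=f-\theta_\infty^2\rho$, where
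$$f=\sum_{m\ge1}\theta_m^2\big(\rho_{P_m}-\mathcal P'(W_m)\big)+\sum_{m\ge1}\theta_m^2\big(\mathcal P'(W_m)-\rho\big)+\theta_0^2(\rho_{P_0}-\rho).$$
By Proposition 11 and scaling, the first sum has Coulomb energy $O(Z^{1/3+8/7+\varepsilon})=O(Z^{31/21+\varepsilon})$. By (6.1) and Lemma 4, the other two terms have squared $L^{6/5}$ norm $O(Z^{2\varepsilon}r_1^{-5})$. Thus $\mathcal C(f)\lesssim Z^{-\varepsilon}R^{-7}$ and $\mathcal C(\rho_\gamma-\rho)\lesssim R^{-7}$.

We next check the particle number. Since $f$ is supported in $\{\ell\le2R\}$,
$$\Big|\int f\Big|\lesssim(R\,\mathcal C(f))^{1/2}=o(R^{-3}).$$
On the other hand, $\int\theta_\infty^2\rho\asymp R^{-3}\ge Z^{31/49}\gg Z^{5/8}$. So $\operatorname{Tr}\gamma\le Z-Z^{5/8}\le N$, and (L) applies.

For the exchange term, let $1/Z\le\ell(y)\le R/2$ and $|x-y|\le c\ell(y)$. There $\sum_{m=0}^M\theta_m(x)\theta_m(y)=1+O(|x-y|^2/\ell^2)$. By Lemma 4, (2.3) and (6.1),
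$$\gamma(x,y)=\Pi_{W(y)}(x-y)+O(\zeta^3\hbar^{1-\varepsilon}).$$
Use $|\gamma|^2\ge\Pi^2-2|\Pi||\gamma-\Pi|$ on this set, and positivity outside it. By (2.3),
$$\frac q2\iint\frac{|\gamma(x,y)|^2}{|x-y|}\ge\frac q{8\pi^3}\int W^2-CZ^\varepsilon\int\zeta^4\hbar-C(Z+R^{-5}).$$
Since $\int\zeta^4\hbar\lesssim Z^{4/3}$, this proves (6.2) and hence Theorem 1. ∎

**Proof of Corollary 2.** The expansion in (a) follows from Theorem 1 and Lemma 12. A nonzero almost periodic function of mean zero has positive upper limit and negative lower limit. The same limits are obtained along the sequence $Z^{1/3}$, because its gaps tend to $0$ and $\Phi$ is uniformly continuous.

For (b) we quote two known facts.

- A configuration whose total energy is at most that of the best splitting into isolated ions has $a\gtrsim Z^{-5/21}$ [Iv, §4.4]. So we may restrict to $a\ge Z^{-1/4}$.
- In that range, the total Thomas–Fermi energy exceeds the sum of the atomic ones by an amount $\gtrsim a^{-7}$, and this excess tends to $0$ as $a\to\infty$ ([BL]; [Iv, §3.2]).

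By Theorem 1 and Step 1, the total quantum energy minus the sum of the atomic energies equals this excess up to $O(Z^{31/21+\varepsilon})$. Both assertions of (b) follow. ∎

## References

[Ba] V. Bach, *Accuracy of mean field approximations for atoms and molecules*, Comm. Math. Phys. 155 (1993).

[BL] H. Brezis, E. H. Lieb, *Long range atomic potentials in Thomas–Fermi theory*, Comm. Math. Phys. 65 (1979).

[Ca] F. Calogero, *Upper and lower limits for the number of bound states in a given central potential*, Comm. Math. Phys. 1 (1965).

[CFS] A. Córdoba, C. Fefferman, L. Seco, *Weyl sums and atomic energy oscillations*, Rev. Mat. Iberoam. 11 (1995), 165–226.

[ES] B.-G. Englert, J. Schwinger, *Atomic-binding-energy oscillations*, Phys. Rev. A 32 (1985).

[FL] C. Fefferman, R. de la Llave, *Relativistic stability of matter I*, Rev. Mat. Iberoam. 2 (1986).

[FS1] C. Fefferman, L. Seco, *Aperiodicity of the Hamiltonian flow in the Thomas–Fermi potential*, Rev. Mat. Iberoam. 9 (1993), 409–551.

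[FS2] C. Fefferman, L. Seco, *On the Dirac and Schwinger corrections to the ground-state energy of an atom*, Adv. Math. 107 (1994).

[GS] G. M. Graf, J. P. Solovej, *A correlation estimate with applications to quantum systems with Coulomb interactions*, Rev. Math. Phys. 6 (1994).

[Hu] W. Hughes, *An atomic energy lower bound that agrees with Scott's correction*, Adv. Math. 79 (1990).

[Iv] V. Ivrii, *Asymptotics of the ground state energy of heavy molecules and related topics*, arXiv:1210.1132.

[IS] V. Ivrii, I. M. Sigal, *Asymptotics of the ground state energies of large Coulomb systems*, Ann. of Math. 138 (1993).

[KN] L. Kuipers, H. Niederreiter, *Uniform Distribution of Sequences*, Wiley, 1974.

[L1] E. H. Lieb, *Thomas–Fermi and related theories of atoms and molecules*, Rev. Mod. Phys. 53 (1981).

[L2] E. H. Lieb, *Variational principle for many-fermion systems*, Phys. Rev. Lett. 46 (1981).

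[L3] E. H. Lieb, *Bound on the maximum negative ionization of atoms and molecules*, Phys. Rev. A 29 (1984).

[LS] E. H. Lieb, B. Simon, *The Thomas–Fermi theory of atoms, molecules and solids*, Adv. Math. 23 (1977).

[OA] OpenAI, *Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms*, preprint, September 2026.

[Pl] Å. Pleijel, *On a theorem by P. Malliavin*, Israel J. Math. 1 (1963).

[SD] R. J. Swenson, S. H. Danforth, *Hypervirial and Hellmann–Feynman theorems applied to anharmonic oscillators*, J. Chem. Phys. 57 (1972).

[Si] H. Siedentop, *On Csányi's and Arias' functional for ground states energy of multi-particle fermion systems: asymptotics*, arXiv:2603.15301.

[So] A. V. Sobolev, *Quasi-classical asymptotics of local Riesz means for the Schrödinger operator in a moderate magnetic field*, Ann. Inst. H. Poincaré Phys. Théor. 62 (1995).

[SW] H. Siedentop, R. Weikard, Comm. Math. Phys. 112 (1987); Invent. Math. 97 (1989).
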